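\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}

\title[Linear growth of multiplicities]{Linear growth of Laplace and Steklov multiplicities on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that on every closed surface the largest possible multiplicity of the $k$-th Laplace eigenvalue grows linearly with $k$. Each conformal class contains a metric for which this multiplicity exceeds $k/2$, and each metric admits a Schr\"odinger operator for which it equals $k+1$. Linear growth also holds for Steklov eigenvalues in fixed genus. In the opposite direction, we lower the leading term $2k$ in the bounds of Besson and Nadirashvili to $3k/2$ on all closed orientable surfaces. On the sphere, the largest multiplicity of the third nonzero eigenvalue is exactly four.
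\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a closed, connected Riemannian surface and let $V\in C^\infty(\Sigma)$. We list the eigenvalues of $-\Delta-V$, with repetitions, as
$$\lambda_0<\lambda_1\le\lambda_2\le\cdots\nearrow+\infty.$$
Let $m_k(\Sigma)$ be the largest multiplicity of $\lambda_k$ over all smooth metrics and potentials. Let $m_k^0(\Sigma)\le m_k(\Sigma)$ be the corresponding number for the Laplace operator, that is, for $V=0$. On a compact manifold with boundary we also consider the Steklov eigenvalues $0=\sigma_0<\sigma_1\le\cdots$, for which some nonzero harmonic function has outward normal derivative $\sigma_k$ times its boundary value.

The two spectra are closely linked. Brisson, Colbois, Girouard and Gittins \cite{BCGG} showed that for a warped product $\Omega\times_h\Sigma$ with two-dimensional fiber and $h=1$ on $\partial\Omega$, the supremum of $\sigma_k$ is $\lambda_k(\Sigma)|\Omega|/|\partial\Omega|$; see also \cite{BCGGL}. Girouard and Lagac\'e \cite{GL} obtained the Laplace spectrum of $\Sigma$ as a limit of Steklov spectra of its subdomains. Such results turn questions about which Steklov spectra can occur into questions about closed surfaces. Besides the size of the eigenvalues, the main known constraint there is on their multiplicity.

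This constraint is special to dimension two \cite{CdV87}. Cheng \cite{Ch} proved that $m_k(\Sigma)$ is finite, and Besson \cite{Be} obtained
\begin{equation}\label{eq:besson}
m_k(\Sigma)\le 2k+4\gamma+1
\end{equation}
for orientable surfaces of genus $\gamma$. Nadirashvili \cite{Na} improved the constant term and gave bounds of the form $2k+C(\Sigma)$ on all surfaces. On the sphere the best bound has been $2k-1$ for $k\ge2$ \cite{HHN}. See \cite{HMN} for planar domains and \cite{BH} for a detailed account. The right-hand side of \eqref{eq:besson} also bounds the multiplicity of $\sigma_k$ in genus $\gamma$, whatever the number of boundary components \cite{KKP}.

The known examples are far from these bounds. The round sphere has multiplicity $2\sqrt k+1$ when $k$ is a square, and we know of no earlier example of larger order on a fixed surface. This leaves the basic question of whether the true growth is of order $\sqrt k$, or at least sublinear. We show that it is linear, and also that the classical slope $2$ is not optimal. For the sphere our results read as follows.

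\begin{theorem}\label{thm:sphere}
For each $k\ge1$,
$$k+1\le m_k(\Sp^2)\le 3\lceil k/2\rceil
\qquad\text{and}\qquad
\lceil k/2\rceil+2\le m_k^0(\Sp^2)\le3\lceil k/2\rceil .$$
\end{theorem}

\subsection{Main results}
The lower bounds hold in every conformal class on every surface, orientable or not.

\begin{theorem}\label{thm:lower}
Let $(\Sigma,g)$ be a closed, connected Riemannian surface.
\begin{enumerate}
\item[(i)] For each $k\ge1$ there is $V\in C^\infty(\Sigma)$ such that the eigenvalues of $-\Delta-V$ satisfy
$$\lambda_{k-1}<\lambda_k=\dots=\lambda_{2k}<\lambda_{2k+1}.$$
\item[(ii)] For each $d\ge0$ there is a smooth metric conformal to $g$ whose Laplace eigenvalues satisfy
$$\lambda_{2d}<\lambda_{2d+1}=\dots=\lambda_{3d+3}<\lambda_{3d+4}.$$
\end{enumerate}
In particular, $m_k(\Sigma)\ge k+1$ and $m_k^0(\Sigma)\ge\lceil k/2\rceil+2$ for all $k\ge1$.
\end{theorem}

It is easy to make many eigenvalues nearly equal by attaching identical bubbles to a surface. The difficulty is that the bubbles interact, and the interaction splits the cluster. We use bubbles whose eigenfunctions look, from a distance, like multipoles of order $m=1$ or $m=2$. If they are placed on the equator of the round sphere and tilted by the angle $\pi/(4m)$, then all their mutual interactions vanish to leading order. A fixed point argument removes the remaining error.

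The resulting multiplicities are stable under perturbation, so they can be passed on to the Steklov problem.

\begin{coro}\label{coro:steklov}
Let $\Sigma$ be a closed, connected surface and let $k\ge1$. One can remove finitely many disjoint discs from $\Sigma$ and choose a smooth metric on the remaining surface so that $\sigma_k$ has multiplicity $\lceil k/2\rceil+2$.
\end{coro}

\begin{rem}
For a large constant warping function $C$, the first Steklov eigenvalues of $\Omega\times_C\Sigma$ are the images of the first Laplace eigenvalues of $\Sigma$ under a strictly increasing function \cite[Section 2.2]{BCGG}. They therefore have the multiplicities given by Theorem \ref{thm:lower}(ii). Part (i) applies equally to the diffusion operators $-\Delta-\frac nh\langle\nabla h,\nabla\,\cdot\,\rangle$ on $\Sigma$: take $h^{n/2}$ to be the positive ground state of $-\Delta-V$.
\end{rem}

Our second main result improves the leading term of \eqref{eq:besson}.

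\begin{theorem}\label{thm:upper}
Let $\Sigma$ be a closed, connected, orientable surface of genus $\gamma$. Then, for each $k\ge1$,
$$m_k(\Sigma)\le 3\lceil k/2\rceil+13\gamma .$$
\end{theorem}

Theorem \ref{thm:sphere} follows from Theorems \ref{thm:lower} and \ref{thm:upper}. In the classical argument, two linear conditions on an eigenfunction produce one more nodal domain, and hence one more eigenvalue below $\lambda_k$. We first deform the potential by a Moutard transformation, which hardly changes the number of such eigenvalues, until many bubbles split off. At each bubble, three linear conditions then produce two eigenvalues: one from the bubble and one from a new nodal crossing.

On the sphere the bound is attained for $k=1,2$. The same method settles the next case, for which \cite{HHN} gives the bound $5$.

\begin{coro}\label{coro:three}
We have $m_3(\Sp^2)=m_3^0(\Sp^2)=4$.
\end{coro}

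\subsection{The optimal slope}
We determine the order of growth, but not the constant. On an orientable surface, the limit points of $m_k/k$ lie in $[1,3/2]$ and those of $m_k^0/k$ lie in $[1/2,3/2]$. We do not know whether metrics and potentials have the same slope. Our constructions differ because a metric corresponds to a positive potential, and to obtain positivity we use quadrupoles rather than dipoles. We have not extended Theorem \ref{thm:upper} to non-orientable surfaces or to the Steklov problem. In Corollary \ref{coro:steklov} we do not control the number of discs.

\section*{Plan of the paper}
Section \ref{sec:prelim} contains a perturbation lemma, the two building blocks of the construction, and the properties of the Moutard transformation that we need. Theorems \ref{thm:lower} and \ref{thm:upper} and their corollaries are proved in Section \ref{sec:proofs}.

\section{Preliminary material}\label{sec:prelim}

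After fixing notation, we prepare the lower bounds in Sections \ref{sec:pert}--\ref{sec:bubble} and the upper bound in Section \ref{sec:moutard}.

\subsection{Index, nullity and nodal sets}\label{sec:nodal}
We write $N(V)$ and $\nu(V)$ for the index and nullity of
$$Q_V(u)=\int_\Sigma\bigl(|\nabla u|^2-Vu^2\bigr).$$
The elements of its kernel are called \emph{zero modes}. The form is unchanged when $(g,V)$ is replaced by $(e^{2f}g,e^{-2f}V)$. In particular, if $V>0$, then the metric $Vg$ has $N(V)$ Laplace eigenvalues below $1$, and the eigenvalue $1$ has multiplicity $\nu(V)$.

We use the following classical facts \cite{Ch,Be}. In a conformal coordinate, the leading Taylor term of a nonzero solution of $\Delta u+Vu=0$ is a nonzero homogeneous harmonic polynomial. Hence vanishing to order at least $p\ge1$ at a point imposes at most $2p-1$ linear conditions. By Courant's theorem, a zero mode has at most $N(V)+1$ nodal domains. Finally, if a nonempty finite graph in $\Sigma$ has vertices of degrees $2j_v$, then by Euler's formula the number $n$ of components of its complement satisfies
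\begin{equation}\label{eq:euler}
n\ge\chi(\Sigma)+\sum_v(j_v-1).
\end{equation}

\subsection{From approximate to exact multiplicity}\label{sec:pert}
The next lemma is a quantitative form of the transversality principle of Arnold and Colin de Verdi\`ere \cite{CdV88}. The vectors $u_a$ in it may have large norm.

\begin{lemma}\label{lem:pert}
Given $c>0$ and $\nu\ge1$, there are $\delta_0,C>0$ with the following property. Let $Q$ be a bounded symmetric form on a real Hilbert space, and let $u_1,\dots,u_\nu$ be vectors. Let $B_X$ be bounded symmetric forms depending linearly on a symmetric $\nu\times\nu$ matrix $X$. Suppose that $0<\delta\le\delta_0$ and that
\begin{enumerate}
\item[(a)] $Q\le-c\|\cdot\|^2$ on a subspace of dimension $N$, and $Q\ge c\|\cdot\|^2$ on a subspace of codimension at most $N+\nu$;
\item[(b)] $\|\sum x_au_a\|\ge c|x|$ for $x\in\R^\nu$, $\|Q(u_a,\cdot)\|\le\delta$ and $|Q(u_a,u_b)|\le\delta$;
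\item[(c)] $\|B_X\|\le|X|/c$, $\|B_X(u_a,\cdot)\|\le|X|/c$ and $|B_X(u_a,u_b)-X_{ab}|\le\delta|X|$.
\end{enumerate}
Then, for some $X$ with $|X|\le C\delta$, the form $Q-B_X$ has index $N$ and nullity $\nu$. Its kernel has a basis within distance $C\delta$ of $u_1,\dots,u_\nu$.
\end{lemma}

\begin{proof}
Let $E$ be the span of the $u_a$, let $\Pi$ be the orthogonal projection onto $E^\perp$, and let $A$ be the operator representing $Q$. By (b), $\|A-\Pi A\Pi\|=O(\delta)$. So $\Pi A\Pi$ satisfies (a) with $c/2$ in place of $c$, and it vanishes on the $\nu$-dimensional space $E$. By the min-max principle, its restriction to $E^\perp$ has index $N$ and no spectrum in $(-c/2,c/2)$. For small $X$, the restriction of $Q^X=Q-B_X$ to $E^\perp$ therefore has index $N$ and a uniformly bounded inverse.

Let $e_a\in E^\perp$ be determined by $Q^X(u_a-e_a,\cdot)=0$ on $E^\perp$. It depends continuously on $X$, and $\|e_a\|=O(\delta+|X|)$. The form $Q^X$ is the direct sum of its restriction to $E^\perp$ and the form with matrix
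$$S(X)_{ab}=Q^X(u_a-e_a,u_b-e_b)=Q^X(u_a,u_b)-Q^X(u_a,e_b).$$
By (b) and (c), $S(X)=-X+O(\delta+|X|^2)$. Thus $X\mapsto X+S(X)$ maps a closed ball of radius $C\delta$ into itself. Brouwer's theorem gives a point of this ball where $S(X)=0$.
\end{proof}

To verify (a) we will cut out small discs. Let $S_\rho$ be the round sphere with finitely many discs of radius $\rho$ and fixed centres removed. For small $\rho$ there are uniformly bounded linear extension operators $H^1(S_\rho)\to H^1(\Sp^2)$; see \cite{RT}.

\begin{lemma}\label{lem:holes}
Let $V\in C^\infty(\Sp^2)$. There is $c>0$ such that, for all small $\rho$,
$$\int_{S_\rho}\bigl(|\nabla u|^2-Vu^2\bigr)\ge c\|u\|^2_{H^1(S_\rho)}$$
on a subspace of codimension at most $N(V)+\nu(V)$.
\end{lemma}

\begin{proof}
Require the extension of $u$ to be orthogonal to all eigenfunctions with nonpositive eigenvalue. Since $V$ is bounded, it is enough to prove the inequality with the $L^2$ norm on the right. If it failed along a sequence $\rho\to0$, normalised extensions would subconverge weakly in $H^1$ and strongly in $L^2$. The limit would be nonzero, satisfy the orthogonality conditions and have $Q_V\le0$, which is impossible.
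\end{proof}

\subsection{Multipoles that do not interact}\label{sec:multipoles}
Let $m\in\{1,2\}$ and consider the constant potential $V_0=m(m-1)$ on the unit sphere $\Sp^2\subset\R^3$. Its zero modes are the spherical harmonics of degree $m-1$. Thus $N(V_0)=m-1$ and $\nu(V_0)=2m-1$. Put
$$f_1(t)=\log(1-t),\qquad f_2(t)=1+t\log(1-t).$$
A direct computation gives, for $y\in\Sp^2$,
\begin{equation}\label{eq:green}
(\Delta_x+V_0)f_m(x\cdot y)=4\pi\delta_y-(2m-1)(x\cdot y)^{m-1}.
\end{equation}

Choose distinct points $p_1,\dots,p_d$ in an open half of the equator. Let $c_a$ be the unit speed geodesic through $p_a=c_a(0)$ whose direction is obtained by turning the eastward direction through the angle $\pi/(4m)$. Define
$$D_aF=\begin{cases}(F\circ c_a)'(0)&\text{if }m=1,\\[2pt]
\frac12\bigl((F\circ c_a)''(0)+F(p_a)\bigr)&\text{if }m=2.\end{cases}$$
This functional annihilates the zero modes of $V_0$. Let $\omega_a(x)$ be the result of applying $D_a$ to $y\mapsto f_m(x\cdot y)$. By \eqref{eq:green}, $(\Delta+V_0)\omega_a=0$ away from $p_a$.

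Let $z$ be the positively oriented stereographic coordinate centred at $p_a$ in which the equator, traversed eastward, is the real axis. Then
\begin{equation}\label{eq:omega}
\omega_a=\begin{cases}-\re\bigl(e^{i\pi/4}z^{-1}\bigr)&\text{if }m=1,\\[4pt]
-\dfrac{1+3|z|^2}{4(1+|z|^2)}\re\bigl(e^{i\pi/4}z^{-2}\bigr)-\dfrac34\,x\cdot p_a&\text{if }m=2.\end{cases}
\end{equation}
Set $\nu=d+2m-1$ and let $\omega_{d+1},\dots,\omega_\nu$ be a basis of zero modes of $V_0$.

\begin{lemma}\label{lem:multipoles}
\begin{enumerate}
\item[(i)] If $a\le d$ and $b\ne a$, then $D_a\omega_b=0$.
\item[(ii)] The products $\omega_a\omega_b$, $1\le a\le b\le\nu$, are linearly independent on each nonempty open subset of $\Sp^2\setminus\{p_1,\dots,p_d\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $b\le d$. If $m=1$, then $d\omega_b$ is the real part of a holomorphic $1$-form away from $p_b$. If $m=2$, then $\Hess\omega_b+\omega_bg$ is a trace-free Codazzi tensor there, so it is the real part of a holomorphic quadratic differential. In both cases $D_a\omega_b$ is a positive multiple of the value of this tensor on the direction $c_a'(0)$.

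Use the coordinate $z$ centred at $p_b$. By \eqref{eq:omega}, the holomorphic $m$-differential has a pole of order $2m$ at $z=0$, with leading coefficient in $e^{i\pi/4}\R$. It has no other pole and its divisor has degree $-2m$. Hence it is a real multiple of $e^{i\pi/4}z^{-2m}dz^m$. At $p_a$ the coordinate $z$ is real, and $dz(c_a'(0))^m\in e^{i\pi/4}\R$. The value of the differential is thus purely imaginary.

(ii) Suppose that $\sum X_{ab}\omega_a\omega_b=0$ on an open set, with $X$ symmetric. By analyticity this holds everywhere off the poles. Fix $a\le d$. The term of order $|z|^{-2m}$ at $p_a$ shows that $X_{aa}=0$. Put $H=\sum_{b\ne a}X_{ab}\omega_b$. The relation now says that $\omega_aH$ is smooth at $p_a$.

If $H\not\equiv0$, let $H_0$ be its leading Taylor term at $p_a$. Then
$$|z|^{-2m}\re(e^{i\pi/4}\bar z^m)\,H_0$$
is a polynomial. This is impossible, because the prime $z\in\C[z,\bar z]$ divides no nonzero real homogeneous harmonic polynomial. So $H\equiv0$. The $\omega_b$ are linearly independent, hence $X_{ab}=0$ for all $b$. What remains is a relation among products of spherical harmonics of degree $0$ or $1$, and these products are independent.
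\end{proof}

\subsection{A model bubble}\label{sec:bubble}
For $w\in\C$ define
$$s(w)=\log\left|\frac{w-1}{w+1}\right|\quad\text{if }m=1,\qquad
s(w)=\log|1-w^{-2}|\quad\text{if }m=2.$$
Fix $R$ such that $|s|<1/2$ for $|w|\ge R/2$. Choose a smooth odd function $\Theta$ that is the identity on $[-2,2]$, is concave and nondecreasing on $[0,\infty)$, and is constant near $+\infty$. By letting $\Theta'$ decrease slowly we arrange that
$$0\le q:=-\Theta''/\Theta\le1/8,$$
where $q=0$ near the origin. Then $U=q(s)|\nabla s|^2$ is smooth, nonnegative and compactly supported in $\{|w|<R\}$.

\begin{lemma}\label{lem:bubble}
\begin{enumerate}
\item[(i)] The form $\int_\C(|\nabla u|^2-Uu^2)$ is negative definite on an $m$-dimensional subspace of $C_c^\infty(\C)$.
\item[(ii)] The form $\int_{|w|<R}(|\nabla u|^2-Uu^2)$ is coercive on a subspace of codimension $m+1$ of $H^1(\{|w|<R\})$.
\end{enumerate}
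\end{lemma}

\begin{proof}
The function $\Theta(s)$ is a smooth zero mode on the Riemann sphere with $m+1$ nodal domains. Courant's theorem gives $m$ negative directions. They can be cut off near infinity because a point has zero capacity. This proves (i).

The set $\{|s|>1\}$ consists of $m+1$ discs and contains the support of $U$. Each disc, with its pole removed, is conformally a half-cylinder with coordinates $\tau=|s|>1$ and $\vartheta$, where $\vartheta$ has period $2\pi$ or $4\pi$. We require $\int u\,d\vartheta=0$ on each of the $m+1$ boundary circles.

On a half-cylinder write $u=u_0(\tau)+u_1$, where $u_1$ has mean zero on every circle. Wirtinger's inequality and $q\le1/8$ give $\int qu_1^2\le\frac12\int|\partial_\vartheta u_1|^2$. Since $u_0(1)=0$,
$$\int_1^\infty\bigl(u_0'^2-qu_0^2\bigr)=\int_1^\infty\Theta^2\bigl((u_0/\Theta)'\bigr)^2>0\qquad\text{unless }u_0=0.$$
As $q$ has compact support, the supremum of $\int qu_0^2/\int u_0'^2$ is attained, so it is less than $1$. Therefore $\int Uu^2\le\theta\int|\nabla u|^2$ on our subspace for some $\theta<1$. The Poincar\'e inequality completes the proof.
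\end{proof}

\subsection{The Moutard transformation}\label{sec:moutard}
On an oriented surface put $[u,v]=*(u\,dv-v\,du)$. This $1$-form is closed when $u$ and $v$ both solve $\Delta u+Vu=0$. Fix linearly independent solutions $w_1,w_2$ and a function $W$ such that $dW=[w_1,w_2]$.

A \emph{triple} $(\psi,y_1,y_2)$ consists of a solution $\psi$ and functions $y_i$ with $dy_i=[w_i,\psi]$. To a triple we attach the smooth function
$$\Phi=W\psi+w_1y_2-w_2y_1.$$
It vanishes for the \emph{trivial} triples $(a_1w_1+a_2w_2,\,a_2W,\,-a_1W)$, $a_i\in\R$.

The following is the classical transformation of Moutard \cite{Mo}, applied twice. Taimanov and Tsarev \cite{TT} used it to construct potentials with zero modes in the plane. We include the verification.

\begin{lemma}\label{lem:moutard}
Suppose that $W$ has no zeros, and set
$$\widetilde V=V+2\Delta\log|W|,\qquad \widetilde w_i=w_i/W,\qquad\widetilde W=-1/W.$$
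Then the $\widetilde w_i$ are solutions for $\widetilde V$, and $d\widetilde W=[\widetilde w_1,\widetilde w_2]$. The map
$$(\psi,y_1,y_2)\mapsto(\Phi/W,\,y_1/W,\,y_2/W)$$
is a linear bijection onto the space of triples for these new data.
\end{lemma}

\begin{proof}
Since $w_1dy_2-w_2dy_1=-\psi\,dW$, we have
\begin{equation}\label{eq:dPhi}
d\Phi=W\,d\psi+y_2\,dw_1-y_1\,dw_2.
\end{equation}
Write $\{u,v\}=*(du\wedge dv)$. If $dy=[u,v]$, then
$$\Delta y=-2\{u,v\},\qquad\langle\nabla y,\nabla F\rangle=u\{v,F\}-v\{u,F\}.$$
Put $J=\{w_1,w_2\}$ and $K=w_1\{w_2,\psi\}-w_2\{w_1,\psi\}$. These identities and \eqref{eq:dPhi} give $\Delta W=-2J$ and
$$\Delta\Phi+V\Phi=2K+2J\psi,\qquad
\langle\nabla W,\nabla\Phi\rangle=WK+JW\psi-J\Phi.$$
It follows that
$$W^2(\Delta+\widetilde V)(\Phi/W)=W(\Delta\Phi+V\Phi)-2\langle\nabla W,\nabla\Phi\rangle+\Phi\,\Delta W=0.$$
Taking $\psi=0$ and constant $y_i$ shows that the $\widetilde w_i$ are solutions.

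Next, $[u/W,v/W]=[u,v]/W^2$, and \eqref{eq:dPhi} yields $[w_i,\Phi]=W\,dy_i-y_i\,dW$. Hence $d\widetilde W=[\widetilde w_1,\widetilde w_2]$ and $d(y_i/W)=[\widetilde w_i,\Phi/W]$. Applying the construction twice sends $(V,w_i,W)$ to $(V,-w_i,W)$ and $(\psi,y_1,y_2)$ to $(\psi,-y_1,-y_2)$. The same holds starting from the new data, so the map is bijective.
\end{proof}

In particular, suppose that the surface is connected and $W$ has finitely many zeros. If $\Phi\equiv0$, then each $y_i/W$ is constant, and so the triple is trivial.

\begin{lemma}\label{lem:index}
Let $\Sigma$ be closed and oriented, of genus $\gamma$, and suppose that $W\ge0$. For $t\ge0$ put $V_t=V+2\Delta\log(1+tW)$. Then
$$N(V_t)\le N(V)+4\gamma.$$
\end{lemma}

\begin{proof}
We consider triples on the universal cover of $\Sigma$. Let $\mathcal T$ be the four-dimensional space of triples
$$(a_1w_1+a_2w_2,\ a_2W+b_1,\ -a_1W+b_2),\qquad a_i,b_i\in\R.$$
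Define
\begin{equation}\label{eq:Tt}
T_t(\psi,y_1,y_2)=\psi+\frac{t(w_1y_2-w_2y_1)}{1+tW}.
\end{equation}
On the cover every solution belongs to a triple. Lemma \ref{lem:moutard}, applied to $\sqrt t\,w_i$ and $1+tW$, shows that $T_t$ maps onto the space of solutions for $V_t$, with a two-dimensional kernel contained in $\mathcal T$. For $t=0$ this is evident. On $\mathcal T$,
\begin{equation}\label{eq:onT}
T_t=\frac{(a_1+tb_2)w_1+(a_2-tb_1)w_2}{1+tW}.
\end{equation}

Let $\tau_1,\dots,\tau_{2\gamma}$ generate the deck group. Let $\mathcal S$ be the space of triples $\xi$ such that $\tau_j^*\xi-\xi\in\mathcal T$ for all $j$. If $T_t\xi$ descends to $\Sigma$, then $\tau_j^*\xi-\xi\in\ker T_t$, so $\xi\in\mathcal S$. By \eqref{eq:onT} there are linear maps $A,B:\mathcal S\to\R^{4\gamma}$, independent of $t$, such that $T_t\xi$ descends if and only if $(A+tB)\xi=0$. Thus $\mathcal S$ is finite-dimensional and
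$$\nu(V_t)=\dim\mathcal S-\operatorname{rank}(A+tB)-2.$$

Let $r\le4\gamma$ be the maximal rank, and put $e(t)=r-\operatorname{rank}(A+tB)$. Some $r\times r$ minor is a nonzero polynomial of degree at most $r$, and it vanishes to order at least $e(t)$ at each $t$. Hence $\sum_te(t)\le4\gamma$. By continuity of the eigenvalues, for $t$ near any $t_0$,
$$N(V_{t_0})\le N(V_t)\le N(V_{t_0})+\nu(V_{t_0})-\nu(V_t)\le N(V_{t_0})+e(t_0).$$
So the index is constant between the finitely many points where $e>0$, and it increases by at most $e(t_0)$ on passing $t_0$.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:lower}}
We first work on the sphere, with the notation of Sections \ref{sec:multipoles} and \ref{sec:bubble}. Fix an open disc $\mathcal O\subset\Sp^2$ whose closure avoids the equator and the north pole.

\begin{proposition}\label{prop:sphere}
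Let $m\in\{1,2\}$ and $d\ge0$. There is $V\in C^\infty(\Sp^2)$, equal to $V_0$ near the north pole, such that
$$N(V)=md+m-1,\qquad\nu(V)=d+2m-1.$$
The pairwise products of a basis of zero modes are linearly independent on $\mathcal O$. If $m=2$, then $V>1$.
\end{proposition}

\begin{proof}
We insert a bubble of size $\eps$ at each $p_a$ and check the hypotheses of Lemma \ref{lem:pert} as $\eps\to0$.

\smallskip\noindent\textbf{Step 1: an exact zero mode for each bubble.}
Consider the finite differences
$$D_a^\eps F=\begin{cases}\frac12F(c_a(\eps))-\frac12F(c_a(-\eps))&\text{if }m=1,\\[2pt]
\frac12F(c_a(\eps))+\frac12F(c_a(-\eps))-\cos\eps\,F(p_a)&\text{if }m=2.\end{cases}$$
They annihilate the zero modes of $V_0$, and $\eps^{-m}D_a^\eps\to D_a$ uniformly on bounded subsets of $C^3$. Let $G_a(x)$ be the result of applying $D_a^\eps$ to $y\mapsto f_m(x\cdot y)$. By \eqref{eq:green},
\begin{equation}\label{eq:source}
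(\Delta+V_0)G_a=4\pi D_a^\eps
\end{equation}
as distributions. Moreover $\eps^{-m}G_a\to\omega_a$ smoothly away from $p_a$.

Use rescaled normal coordinates $x=\exp_{p_a}(\eps w)$, with $c_a$ as the real axis. In these coordinates $G_a\to s$ smoothly away from the poles of $s$, and $G_a-s=o(1)(1+|s|)$ on $\{|w|\le R\}$. Here we use that the coefficients of $D_a^\eps$ have sum $O(\eps^2)$.

Let $\mathcal B_a$ be the disc of radius $R\eps$ about $p_a$. The function $h_a=(x\cdot p_a)^{m-1}$ is a positive solution of $(\Delta+V_0)h_a=0$ on it. With $s_a=G_a/h_a$, define on $\mathcal B_a$
$$v_a=\eps^{-m}h_a\Theta(s_a),\qquad U_a=q(s_a)|\nabla s_a|^2.$$
Outside $\mathcal B_a$ put $v_a=\eps^{-m}G_a$ and $U_a=0$. For small $\eps$ both functions are smooth on $\Sp^2$, and $\eps^2U_a\to U$ uniformly in the rescaled coordinates. Since $\operatorname{div}(h_a^2\nabla s_a)=0$ away from the poles,
\begin{equation}\label{eq:exact}
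(\Delta+V_0+U_a)v_a=0\quad\text{on }\Sp^2.
\end{equation}
For $d<a\le\nu$ put $v_a=\omega_a$ and $U_a=0$, so that \eqref{eq:exact} still holds.

Below, the index $l$ runs from $1$ to $d$. Set $Q=Q_{V_0+\sum U_l}$ and give $H^1(\Sp^2)$ the norm
$$\|u\|^2=\int_{\Sp^2}\Bigl(|\nabla u|^2+u^2+\sum_lU_lu^2\Bigr).$$
Let $\eta_l$ be a logarithmic cutoff equal to $1$ within distance $\eps^{1/2}$ of $p_l$ and to $0$ beyond distance $\eps^{1/4}$. Then $\|\eta_l\|_{H^1}\to0$ and $\|\eta_l\|=O(1)$.

\smallskip\noindent\textbf{Step 2: the spectral gap.}
Lemma \ref{lem:bubble}(i) provides $m$ uniformly negative directions at each bubble. If $m=2$, the function $1-\sum\eta_l$ provides one more, and its support is disjoint from the others.

Now split the integrals over the discs $\mathcal B_l$ and their complement. Apply Lemma \ref{lem:bubble}(ii) on each rescaled disc, and Lemma \ref{lem:holes} for $V_0$ on the complement. This gives $Q\ge c\|\cdot\|^2$ on a subspace of codimension at most $(m+1)d+3m-2$, with $c$ independent of $\eps$. Hypothesis (a) therefore holds with $N=md+m-1$.

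\smallskip\noindent\textbf{Step 3: the interactions.}
For $1\le a\le\nu$ let
$$u_a=v_a-\sum_{l\ne a}v_a(p_l)\,\eta_l.$$
Then $u_a=O(\eps)$ on $\mathcal B_l$ for $l\ne a$, while $u_a=v_a$ on $\mathcal B_a$ if $a\le d$. Also $u_a\to\omega_a$ uniformly on $\mathcal O$, which gives the first inequality in (b). By \eqref{eq:exact},
$$Q(u_a,u)=-\sum_{l\ne a}\Bigl(v_a(p_l)\,Q_{V_0}(\eta_l,u)+\int U_lu_au\Bigr).$$
Since $\int U_l$ is bounded, we obtain $\|Q(u_a,\cdot)\|\to0$.

This estimate and $\|\eta_l\|=O(1)$, together with \eqref{eq:exact} for $v_b$, give
$$Q(u_a,u_b)=Q(u_a,v_b)+o(1)=-\sum_{l\ne b}\int U_lu_av_b+o(1).$$
The terms with $l\ne a$ are $O(\eps)$. The only other possible term has $l=a\le d$ and $a\ne b$. On $\mathcal B_a$ the function $v_b$ solves $(\Delta+V_0)v_b=0$, and $v_a-\eps^{-m}G_a$ has compact support. So \eqref{eq:exact}, Green's formula and \eqref{eq:source} yield
$$-\int U_av_av_b=\int_{\mathcal B_a}v_b\,(\Delta+V_0)v_a=4\pi\eps^{-m}D_a^\eps v_b\longrightarrow4\pi D_a\omega_b.$$
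The limit is zero by Lemma \ref{lem:multipoles}(i). Thus (b) holds with $\delta\to0$.

\smallskip\noindent\textbf{Step 4: the correction.}
By Lemma \ref{lem:multipoles}(ii) there are functions $\beta_X\in C_c^\infty(\mathcal O)$, linear in $X$, such that $\int\beta_X\omega_a\omega_b=X_{ab}$. The forms $B_X(u,v)=\int\beta_Xuv$ satisfy (c). Lemma \ref{lem:pert} gives $X=o(1)$ for which
$$V=V_0+\sum_lU_l+\beta_X$$
has the stated index and nullity. A basis of its zero modes converges to $(\omega_a)$ in $L^2(\mathcal O)$, so their products are independent for small $\eps$. Since $U_l\ge0$, we have $V>1$ when $m=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We transplant the potential $V$ of Proposition \ref{prop:sphere} to $\Sigma$. Take a conformal chart $\{|z|<2\}$ on $\Sigma$ and put $w=1/z$. For small $\rho$, the metric
$$\frac{4\rho^2|dw|^2}{(1+\rho^2|w|^2)^2}$$
identifies $\{|z|\le1\}$ with the round sphere minus a cap of radius about $2\rho$ at the north pole. Call this part $S$, and call its complement $\Sigma'$. Extend the metric to a metric $g_\rho$ conformal to $g$, in such a way that $\rho^{-2}g_\rho$ converges smoothly on $\Sigma\setminus\{|z|<1/2\}$. Extend $V$ by the constant $V_0$. We use the norm of $H^1(\Sigma,g_\rho)$.

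Let $\mathcal A=\{1/2\le|z|\le1\}\subset S$. The rescaled Poincar\'e inequality on $\Sigma'\cup\mathcal A$ gives
$$\int_{\Sigma'}u^2\le C\rho^2\int_{\Sigma'\cup\mathcal A}|\nabla u|^2+C\int_{\mathcal A}u^2=O(\rho)\|u\|^2.$$
For the last step, extend $u|_S$ to $\Sp^2$ and use the embedding $H^1\subset L^4$. Together with Lemma \ref{lem:holes}, this gives the coercivity in (a). The negative directions on the sphere can be cut off near the pole, so (a) holds.

Modify a basis $(\psi_a)$ of zero modes so that each function is constant within distance $4\rho$ of the pole. This can be done with an error $O(\rho)$ in $H^1(\Sp^2)$. Extending these functions by their constant values to $\Sigma'$ gives functions $u_a$ that satisfy (b) with $\delta\to0$. The products $\psi_a\psi_b$ are independent on $\mathcal O$, which gives (c) as in Step 4.

Lemma \ref{lem:pert} now yields a potential $V'$ on $(\Sigma,g_\rho)$ with the same index and nullity as $V$. The products of a basis of its zero modes are again independent. For $m=1$ and $d=k$, the index is $k$ and the nullity is $k+1$, and conformal invariance gives (i). For $m=2$, the index is $2d+1$, the nullity is $d+3$ and $V'>0$, so the metric $V'g_\rho$ gives (ii). The bound on $m_k^0$ follows on taking $d=\lceil k/2\rceil-1$.
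\end{proof}

\subsection{Proof of Corollary \ref{coro:steklov}}
Give $\Sigma$ the metric just constructed, with $d=\lceil k/2\rceil-1$. Then $\lambda_k=1$, and the pairwise products of a basis of its eigenspace are independent.

We use the homogenisation theorem of \cite{GL}, in the form given in \cite[Theorem 1.12]{GKL}. It provides domains $\Omega^\eps\subset\Sigma$, obtained by removing finitely many disjoint discs, such that $|\Omega^\eps|\to|\Sigma|$ and
$$\sigma_j(\Omega^\eps)\,|\partial\Omega^\eps|\longrightarrow\lambda_j\,|\Sigma|\qquad\text{for each }j.$$
Along a subsequence, the harmonic extensions of the Steklov eigenfunctions, normalised in mean square on the boundary, converge strongly in $H^1(\Sigma)$ to corresponding Laplace eigenfunctions.

Let $\kappa=\sigma_k(\Omega^\eps)$. On $H^1(\Omega^\eps)$ put
$$Q(u)=\int_{\Omega^\eps}|\nabla u|^2-\kappa\int_{\partial\Omega^\eps}u^2,\qquad
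\|u\|^2=\int_{\Omega^\eps}|\nabla u|^2+\kappa\int_{\partial\Omega^\eps}u^2.$$
Let $u_a$, for $2d+1\le a\le3d+3$, be Steklov eigenfunctions normalised by $\kappa\int_{\partial\Omega^\eps}u_au_b=\delta_{ab}$, and let $\psi_a$ be their limits. Since $\sigma_j/\kappa\to\lambda_j$, hypotheses (a) and (b) hold with $N=2d+1$ and $\nu=d+3$. For $\beta\in C^\infty(\Sigma)$, strong convergence gives
$$\kappa\int_{\partial\Omega^\eps}\beta u_au_b=\frac\kappa{\sigma_a}\int_{\Omega^\eps}\langle\nabla u_a,\nabla(\beta u_b)\rangle\longrightarrow\int_\Sigma\beta\psi_a\psi_b.$$
In particular, the $\psi_a$ form an orthonormal basis of the eigenspace.

Choose smooth $\beta_X$, linear in $X$, with $\int_\Sigma\beta_X\psi_a\psi_b=X_{ab}$. Then the forms $B_X(u,v)=\kappa\int_{\partial\Omega^\eps}\beta_Xuv$ satisfy (c). Take the small matrix $X$ given by Lemma \ref{lem:pert}, and multiply the metric by $(1+\beta_X)^2$. For the new metric, $\kappa$ is a Steklov eigenvalue of multiplicity $d+3$, with exactly $2d+1$ eigenvalues below it. \qed

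\subsection{Proof of Theorem \ref{thm:upper}}
Replace $V$ by $V+\lambda_k$, and write $N=N(V)\le k$ and $\nu=\nu(V)$. We choose a pair of zero modes for which $W$ is nonnegative and has many zeros, and then let $t\to\infty$ in Lemma \ref{lem:index}. At each point under consideration, $z$ denotes a conformal coordinate centred there.

\begin{lemma}\label{lem:contacts}
Suppose that $\nu\ge2\gamma+2$. There are independent zero modes $w_1,w_2$ and a function $W\ge0$ with $dW=[w_1,w_2]$ whose zero set $P$ is finite and has the following properties.
\begin{enumerate}
\item[(i)] At each $x\in P$, the functions $w_1,w_2$ vanish to the same order $p_x\ge1$ and have independent leading terms. Moreover $W=c|z|^{2p_x}+O(|z|^{2p_x+1})$ with $c>0$.
\item[(ii)] $2\sum_{x\in P}p_x\ge\nu-2\gamma-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a zero mode $w_1\ne0$. Let $\mathcal W$ be the space of functions $W$ such that $dW=[w_1,w]$ for some zero mode $w$. By unique continuation, $W$ determines $w$ modulo $w_1$. Exactness imposes at most $2\gamma$ conditions on $w$, and $\mathcal W$ contains the constants. So $\dim\mathcal W\ge\nu-2\gamma\ge2$.

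The nonnegative functions in $\mathcal W$ form a closed pointed cone with $1$ in its interior. Let $W$ span an extreme ray, and write $dW=[w_1,w_2]$. Then $W$ is not constant, so $w_1$ and $w_2$ are independent.

Suppose that $W(x)=0$. After a change of basis of determinant one, we may assume that $w_1,w_2$ have independent leading terms $H_1,H_2$ at $x$, of degrees $p$ and $p'$. The leading term $W_0$ of $W$ satisfies $dW_0=[H_1,H_2]\ne0$. In polar coordinates,
$$(p+p')W_0=H_2\,\partial_\theta H_1-H_1\,\partial_\theta H_2.$$
If $p\ne p'$, the right-hand side has mean zero on circles, which contradicts $W\ge0$. Hence $p=p'\ge1$, and the right-hand side is a nonzero multiple of $|z|^{2p}$. These conclusions do not depend on the basis. This proves (i) and shows that $P$ is finite.

Now let $W'\in\mathcal W$, with $dW'=[w_1,w]$. For each $x\in P$, require that $W'(x)=0$ and that $w$ vanish to order at least $p_x$ at $x$. These are at most $2\sum p_x$ linear conditions on $W'$. They imply $W'=O(|z|^{2p_x})$ at each $x$, and hence $|W'|\le CW$ on $\Sigma$. By extremality, $W'$ is a multiple of $W$. Thus $\dim\mathcal W-2\sum p_x\le1$, which gives (ii).
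\end{proof}

Fix these data and let $\widetilde V=V+2\Delta\log W$ on $\Sigma\setminus P$. By Lemma \ref{lem:contacts}(i), $\widetilde V=O(|z|^{-1})$ at each point of $P$. For a nontrivial triple $(\psi,y_1,y_2)$ defined on all of $\Sigma$, the function $\widetilde\psi=\Phi/W$ is a nonzero solution for $\widetilde V$.

\begin{lemma}\label{lem:local}
At each $x\in P$ there is an integer $j_x\ge-p_x$ such that
$$\widetilde\psi=\re(\alpha z^{j_x})+O(|z|^{j_x+1}),$$
where the leading term is not identically zero and the expansion can be differentiated. If $\psi(x)=y_1(x)=y_2(x)=0$, then $j_x\ge0$. If in addition $p_x=1$, then $j_x\ge2$.
\end{lemma}

\begin{proof}
A function that satisfies $|\Delta u|\le C|u|/|z|$ and vanishes to infinite order at the origin vanishes nearby \cite[Theorem 17.2.6]{Ho}. Hence the smooth function $\Phi$ has a nonzero leading Taylor term $\Phi_0$, whose degree is at least $p_x$. Rescaling the equation shows that the homogeneous function $\Phi_0/|z|^{2p_x}$ is harmonic on $\C\setminus\{0\}$. This gives the expansion.

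If $y_1(x)=y_2(x)=0$, then $y_i=O(|z|^{p_x})$. So $\Phi=O(|z|^{2p_x})$ and $j_x\ge0$. Suppose also that $\psi(x)=0$ and $p_x=1$. The gradients of $w_1,w_2$ at $x$ are independent, so after subtracting a trivial triple we have $\psi=O(|z|^2)$. Then $y_i=O(|z|^3)$ and $\Phi=O(|z|^4)$, which gives $j_x\ge2$.
\end{proof}

The closure of the nodal set of $\widetilde\psi$ is therefore a finite graph, with $2|j_x|$ arcs ending at $x\in P$. We call $x$ a \emph{pole} if $j_x<0$. The following extension of Courant's theorem is the main step.

\begin{proposition}\label{prop:courant}
If $\widetilde\psi$ has $n$ nodal domains, then
$$N+4\gamma\ge n-1+\sum_{x\in P,\ j_x\ge0}(2p_x-1).$$
\end{proposition}

\begin{proof}
By Lemma \ref{lem:index} it is enough to find this many negative directions for $Q_{V_t}$ when $t$ is large.

\smallskip\noindent\textbf{The bubbles.}
Let $x\in P$ and $p=p_x$. Substitute $z=(ct)^{-1/(2p)}e^{\tau+i\theta}$, with $c$ as in Lemma \ref{lem:contacts}(i). Then $1+tW\to1+e^{2p\tau}$ smoothly on compact subsets of the cylinder. On fixed compactly supported functions, $Q_{V_t}$ converges to
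$$\int\Bigl(u_\tau^2+u_\theta^2-\frac{2p^2}{\cosh^2p\tau}\,u^2\Bigr)d\tau\,d\theta.$$
The function $e^{il\theta}/\cosh p\tau$ is an eigenfunction of this form, with eigenvalue $l^2-p^2$. Take real and imaginary parts for $|l|<p$ and cut them off. This gives $2p-1$ negative directions of $Q_{V_t}$, with supports shrinking to $x$.

\smallskip\noindent\textbf{The limiting form.}
Let $\psi_t=T_t(\psi,y_1,y_2)$ be the zero mode of $V_t$ given by \eqref{eq:Tt}. Away from $P$ we have $\psi_t\to\widetilde\psi$ and $V_t\to\widetilde V$ smoothly. Put $L=-\Delta-\widetilde V$.

Let $\mathcal U$ be the space of locally Lipschitz functions $u$ on $\Sigma\setminus P$ that equal a constant multiple $a_x\widetilde\psi$ near each $x\in P$. For such $u$ the distribution $Lu$ has compact support in $\Sigma\setminus P$. So $\widetilde Q(u,u')=\langle Lu,u'\rangle$ is defined on $\mathcal U$.

Given a finite-dimensional subspace of $\mathcal U$, choose cutoffs $\zeta_x$ equal to $1$ near $x$, with small enough supports, and set
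$$u_t=u+\sum_{x\in P}a_x\zeta_x(\psi_t-\widetilde\psi)\in H^1(\Sigma).$$
In a fixed neighbourhood of $x$ we have $u_t=a_x\psi_t$, and hence $(\Delta+V_t)u_t=0$ there. This has two consequences. First, $Q_{V_t}(u_t,u_t')\to\widetilde Q(u,u')$, so that $\widetilde Q$ is symmetric. Second, for large $t$ the function $u_t$ is $Q_{V_t}$-orthogonal to the negative directions in the bubbles. Therefore
\begin{equation}\label{eq:split}
N+4\gamma\ge\operatorname{ind}\widetilde Q+\sum_{x\in P}(2p_x-1).
\end{equation}

\smallskip\noindent\textbf{The nodal domains.}
Consider the functions $\chi$ that are constant on each nodal domain of $\widetilde\psi$ and take a single value near each pole. At most $2p_x$ sectors meet at a pole $x$. So, modulo constants, these functions have a basis $\chi_1,\dots,\chi_r$ with
\begin{equation}\label{eq:r}
r\ge n-1-\sum_{j_x<0}(2p_x-1).
\end{equation}
On a regular nodal arc, $L(\chi\widetilde\psi)$ is a measure whose density is $|\nabla\widetilde\psi|$ times the jump of $\chi$, up to sign. It vanishes on all arcs only if $\chi$ is constant. Hence there are $\varphi_1,\dots,\varphi_r\in C_c^\infty(\Sigma\setminus P)$ such that $\langle L(\chi_i\widetilde\psi),\varphi_j\rangle=\delta_{ij}$.

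The function $\widetilde\psi$ is bounded near the points of $P$ that are not poles. Let $\zeta$ be a smooth logarithmic cutoff that vanishes near these points and equals $1$ outside small neighbourhoods of them. Then $\zeta\chi_i\widetilde\psi\in\mathcal U$, and integration by parts on each nodal domain gives
$$\widetilde Q(\zeta\chi_i\widetilde\psi,\zeta\chi_j\widetilde\psi)=\int\chi_i\chi_j\widetilde\psi^2|\nabla\zeta|^2.$$
This can be made arbitrarily small while keeping $\zeta=1$ on the supports of the $\varphi_j$. The matrix of $\widetilde Q$ on the functions $\zeta\chi_i\widetilde\psi$ and $\varphi_j$ is then arbitrarily close to a fixed matrix $\left(\begin{smallmatrix}0&I\\I&*\end{smallmatrix}\right)$, which has signature $(r,r)$. Thus $\operatorname{ind}\widetilde Q\ge r$, and the result follows from \eqref{eq:split} and \eqref{eq:r}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
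Let $\ell=\lfloor(\nu-4\gamma-1)/3\rfloor$, so that $\nu\le3\ell+4\gamma+3$. We may assume $\ell\ge1$. Lemma \ref{lem:contacts} then applies and gives $\sum_Pp_x\ge3\ell/2$. Choose a subset $P'\subset P$ with $\min(\ell,|P|)$ elements.

The triples on $\Sigma$ form a space of dimension at least $\nu+2-4\gamma\ge3\ell+3$, and the trivial ones form a plane. Hence some nontrivial triple has $\psi=y_1=y_2=0$ on $P'$. Let $\ell_1$ be the number of points of $P'$ with $p_x=1$, and put
$$E=2\ell_1+\sum_{x\in P',\ p_x\ge2}(2p_x-1).$$
By Lemma \ref{lem:local}, no point of $P'$ is a pole, and the nodal graph has at least $\ell_1$ vertices of degree at least four. If $\ell_1\ge1$, then \eqref{eq:euler} gives $n\ge\ell_1+2-2\gamma$. Proposition \ref{prop:courant} therefore yields $N+6\gamma\ge E+1$ if $\ell_1\ge1$, and $N+6\gamma\ge E$ if $\ell_1=0$.

If $|P'|=\ell$, then $E\ge2\ell$, and even $E\ge3\ell$ when $\ell_1=0$. If $P'=P$, then $E\ge\frac32\sum_Pp_x>2\ell$. In every case,
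$$k+6\gamma\ge N+6\gamma\ge2\ell+1.$$
So $\ell\le\lceil k/2\rceil-1+3\gamma$, and $\nu\le3\lceil k/2\rceil+13\gamma$.
\end{proof}

\subsection{Proof of Corollary \ref{coro:three}}
Theorem \ref{thm:lower}(ii) with $d=1$ gives $m_3^0(\Sp^2)\ge4$. Suppose that a potential on $\Sp^2$ has $N\le3$ and $\nu\ge5$. Take $W$ from Lemma \ref{lem:contacts} and fix $x\in P$. The triples with $\psi(x)=y_1(x)=y_2(x)=0$ give a space $\mathcal V$ of functions $\widetilde\psi$, of dimension at least two.

Some nonzero element of $\mathcal V$ vanishes at a point outside $P$, and so has $n\ge2$. If $p_x\ge2$, Proposition \ref{prop:courant} would give $N\ge4$. Since $x$ was arbitrary, $p_{x'}=1$ for all $x'\in P$.

Every nonzero $\widetilde\psi\in\mathcal V$ now has $j_x\ge2$, and thus $n\ge3$ by \eqref{eq:euler}. Proposition \ref{prop:courant} forces $n=3$, and $j_{x'}=-1$ for every other $x'\in P$. By \eqref{eq:euler} again, $j_x=2$ and the nodal set has no singular point outside $P$.

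The orders at the points of $P$ are therefore constant on $\mathcal V\setminus\{0\}$, and all other zeros are regular. So the nodal graph moves by an isotopy as $\widetilde\psi$ varies in this connected set. In particular, $\widetilde\psi$ and $-\widetilde\psi$ have the same number of positive nodal domains. This makes $n$ even, a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{BH} P. B\'erard and B. Helffer, \emph{Upper bounds on eigenvalue multiplicities for surfaces of genus 0 revisited}, arXiv:2202.06587.

\bibitem{Be} G. Besson, \emph{Sur la multiplicit\'e de la premi\`ere valeur propre des surfaces riemanniennes}, Ann. Inst. Fourier 30 (1980), 109--128.

\bibitem{BCGG} J. Brisson, B. Colbois, A. Girouard and K. Gittins, \emph{Upper bounds for the Steklov eigenvalues of warped products}, arXiv preprint, December 2025.

\bibitem{BCGGL} J. Brisson, B. Colbois, A. Girouard, K. Gittins and J. Lagac\'e-Taylor, \emph{Sharp upper bounds for Steklov eigenvalues on warped products}, arXiv:2610.13738.

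\bibitem{Ch} S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. 51 (1976), 43--55.

\bibitem{CdV87} Y. Colin de Verdi\`ere, \emph{Construction de laplaciens dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ec. Norm. Sup\'er. 20 (1987), 599--615.

\bibitem{CdV88} Y. Colin de Verdi\`ere, \emph{Sur une hypoth\`ese de transversalit\'e d'Arnold}, Comment. Math. Helv. 63 (1988), 184--193.

\bibitem{GKL} A. Girouard, M. Karpukhin and J. Lagac\'e, \emph{Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems}, Geom. Funct. Anal. 31 (2021), 513--561.

\bibitem{GL} A. Girouard and J. Lagac\'e, \emph{Large Steklov eigenvalues via homogenisation on manifolds}, Invent. Math. 226 (2021), 1011--1056.

\bibitem{HHN} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof and N. Nadirashvili, \emph{On the multiplicity of eigenvalues of the Laplacian on surfaces}, Ann. Global Anal. Geom. 17 (1999), 43--48.

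\bibitem{HMN} T. Hoffmann-Ostenhof, P. W. Michor and N. Nadirashvili, \emph{Bounds on the multiplicity of eigenvalues for fixed membranes}, Geom. Funct. Anal. 9 (1999), 1169--1188.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{KKP} M. Karpukhin, G. Kokarev and I. Polterovich, \emph{Multiplicity bounds for Steklov eigenvalues on Riemannian surfaces}, Ann. Inst. Fourier 64 (2014), 2481--2502.

\bibitem{Mo} T. Moutard, \emph{Sur la construction des \'equations de la forme $\frac1z\frac{d^2z}{dx\,dy}=\lambda(x,y)$ qui admettent une int\'egrale g\'en\'erale explicite}, J. \'Ec. Polytech. 45 (1878), 1--11.

\bibitem{Na} N. Nadirashvili, \emph{Multiple eigenvalues of the Laplace operator}, Math. USSR-Sb. 61 (1988), 225--238.

\bibitem{RT} J. Rauch and M. Taylor, \emph{Potential and scattering theory on wildly perturbed domains}, J. Funct. Anal. 18 (1975), 27--59.

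\bibitem{TT} I. A. Taimanov and S. P. Tsarev, \emph{Two-dimensional rational solitons and their blowup via the Moutard transformation}, Theoret. and Math. Phys. 157 (2008), 1525--1541.

\end{thebibliography}

\end{document}
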